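\documentclass[12pt]{amsart}
\usepackage[a4paper, left=28mm, right=28mm, top=28mm, bottom=34mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mh}{\mathfrak{h}}
\newcommand{\mt}{\mathfrak{t}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\tp}[1]{{}^{t}\!{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\spe}{sp}

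\title[Chow motives of K3 surfaces]{On the Chow motives of $K3$ surfaces with Picard number at least four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a $K3$ surface with Picard number at least $4$, over an algebraically closed field of any characteristic, has a Chow motive of abelian type. In particular, it satisfies the finite-dimensionality conjecture of Kimura and O'Sullivan. The same holds for all elliptic $K3$ surfaces, double planes and quartics. For these surfaces we also prove Voisin's conjecture on zero-cycles on the square, and we show that an isometry of the transcendental motive is determined by its action on cohomology. For $K3$ surfaces with complex multiplication by a field of degree at most $18$, it follows that the complex multiplication and the formula for Frobenius hold modulo rational equivalence. The proofs use the algebraicity of the Kuga--Satake correspondence, obtained in a recent preprint of OpenAI, a spreading argument of Voisin, and the theorem of Huybrechts on isogenous $K3$ surfaces.
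\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $X$ be a $K3$ surface over an algebraically closed field $k$, and let $\rho(X)$ be its Picard number. All $K3$ surfaces in this paper are projective. The Chow motive of $X$ with rational coefficients decomposes as
\[
\mh(X)=\one\oplus\LL^{\oplus\rho(X)}\oplus\mt(X)\oplus\LL^{2},
\]
where $\LL$ is the Lefschetz motive and $\mt(X)$ is the \textit{transcendental motive}. A Chow motive is \textit{of abelian type} if it is a direct summand of a finite sum of motives $\mh(B)\otimes\LL^{n}$ with $B$ an abelian variety. It is \textit{finite-dimensional} if it is the sum of a motive with a vanishing exterior power and a motive with a vanishing symmetric power. Motives of abelian type are finite-dimensional, and Kimura and O'Sullivan conjectured that all Chow motives are; see \cite{Kimura}.

Much of the arithmetic of $K3$ surfaces rests on the fact that their cohomology behaves like that of abelian varieties. For example, Ito \cite{Ito} used Rizov's main theorem of complex multiplication to determine the reductions of $K3$ surfaces with complex multiplication $(CM)$, and the answer is parallel to Deuring's theorem for elliptic curves. The expected reason is that $\mh(X)$ itself is of abelian type. This has been known only for special families; see Remark \ref{rem:known}.

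We put
\[
\Sigma:=\{\,2,4,6,8,10,12,14,16,18,22\,\}.
\]
The following theorem is the main result of this paper.

\begin{thm}\label{thm:main}
Let $X$ be a $K3$ surface over an algebraically closed field $k$ of any characteristic. Assume that at least one of the following conditions holds:
\begin{itemize}
\item[(a)] $\rho(X)\geq 4$.
\item[(b)] There is a class $D\in\Pic(X)\otimes_{\Z}\Q$ with $(D,D)\in\Sigma$.
\end{itemize}
Then there is an abelian variety $B$ over $k$ such that $\mt(X)$ is a direct summand of $\mh^{2}(B)$ and $\bigwedge^{2}\mt(X)$ is a direct summand of $\mh^{2}(B)\otimes\LL$. In particular, $\mh(X)$ is of abelian type and finite-dimensional.
\end{thm}

Condition (b) holds for double planes and for complete intersections in projective space, including those with Picard number $1$. It also holds whenever $X$ has a genus one fibration, because a non-degenerate isotropic quadratic space represents every rational number. Theorem \ref{thm:main} does not cover all $K3$ surfaces. For each $\rho\leq3$ there are surfaces with Picard number $\rho$ which violate (b), and we do not settle the problem for them; see Example \ref{ex:fail}.

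The second result concerns cycles on $X\times X$. We write $\tp{f}$ for the transpose of a correspondence $f$. Over $\C$, we write $T(X)\subset H^{2}(X,\Q)$ for the orthogonal complement of the divisor classes.

\begin{thm}\label{thm:cycles}
Let $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(1)] For any zero-cycles $a,b$ of degree $0$ on $X$, the zero-cycles $a\times b$ and $b\times a$ are rationally equivalent on $X\times X$.
\item[(2)] If $g\in\End(\mt(X))$ satisfies $\tp{g}\circ g=1$ and acts as the identity on cohomology, then $g=1$.
\item[(3)] Assume that $k=\C$, and let $X'$ be a second surface as in Theorem \ref{thm:main}. Let $\phi\colon T(X)\to T(X')$ be an isomorphism of Hodge structures which multiplies the intersection product by $c\in\Q^{\times}$. Then $\phi$ is induced by a unique isomorphism $f\colon\mt(X)\to\mt(X')$ with $\tp{f}\circ f=c$.
\end{enumerate}
\end{thm}

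Assertion (1) was conjectured for all complex $K3$ surfaces by Voisin \cite{Voisin96}.

Finally, we return to the setting of \cite{Ito}. Let $X_{\C}$ be a complex $K3$ surface with $CM$ by $E$. This means that $E=\End_{\mathrm{Hdg}}(T(X_{\C}))$ is a $CM$ field and $\dim_{E}T(X_{\C})=1$. We embed $E$ in $\C$ through its action on $H^{2,0}(X_{\C})$, and we take a model $X_{K}$ over a number field $K$ with $E\subset K\subset\C$. The motive $\mt(X_{\C})$ descends to a motive $\mt(X_{K})$ over $K$. Let $v$ be a finite place of $K$ at which $X_{K}$ has a smooth projective model, and let $q$ be the cardinality of its residue field. There is an element $\eta_{v}\in E$ with $\eta_{v}\overline{\eta}_{v}=1$ such that the geometric Frobenius at $v$ acts as $\eta_{v}$ on $T(X_{\C})\otimes\Q_{\ell}(1)$ for $\ell\nmid q$; see \cite[Section 4]{Ito}.

\begin{thm}\label{thm:CM}
Assume that $[E:\Q]\leq18$, or that $X_{\C}$ satisfies \textup{(b)}.
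\begin{enumerate}
\item[(1)] The motive $\mt(X_{\C})$ is a direct summand of $\mh^{2}(B)$ for an abelian variety $B$ with $CM$.
\item[(2)] The action of $E$ on $T(X_{\C})$ lifts to a unique homomorphism of $\Q$-algebras $\iota\colon E\to\End(\mt(X_{K}))$ with $\tp{\iota(e)}=\iota(\overline{e})$ for all $e\in E$.
\item[(3)] The Frobenius endomorphism of the reduction of $\mt(X_{K})$ at $v$ is equal, modulo rational equivalence, to the reduction of $\iota(q\eta_{v})$.
\end{enumerate}
\end{thm}

\begin{rem}
All three theorems depend on the algebraicity of the Kuga--Satake correspondence for complex $K3$ surfaces. This is the main theorem of the preprint \cite{OpenAI-KS}, and we quote it as Theorem \ref{thm:KS}. The existence part of Theorem \ref{thm:cycles} (3) also uses the Hodge conjecture for products of $K3$ surfaces \cite{OpenAI-Hodge}. These are statements about cohomology classes. By themselves they do not exclude a non-zero summand of $\mt(X)$ with zero cohomology; see Remark \ref{rem:phantom}.
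\end{rem}

\begin{rem}\label{rem:known}
Finite-dimensionality is classical for surfaces dominated by products of curves, such as Kummer surfaces. Pedrini proved it for complex $K3$ surfaces with Picard number $19$ or $20$ \cite{Pedrini}. More recent cases include a $9$-dimensional family due to Bolognesi and Laterveer \cite{BL}, countably many $4$-dimensional families with generic Picard number $16$ due to Floccari and Fu \cite[Theorem M]{FF}, and the Heisenberg-invariant quartics due to Gu \cite{Gu}.
\end{rem}

\begin{rem}\label{rem:Voisin}
The closest earlier result is due to Voisin \cite[Section 3]{Voisin14}. For polarized $K3$ surfaces of small degree, she showed how to pass from an algebraic Kuga--Satake correspondence to an identity modulo rational equivalence by spreading out over the moduli space. Section \ref{sec:small} is a version of her argument. Isogenies have also been used before to enlarge known families, for instance in \cite{Gu}. The point added here is that, under (a), the isogeny class of $X$ always meets the range of Voisin's argument. The same numerical condition can be imposed on a lifting, and this gives the theorem in positive characteristic.
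\end{rem}

\begin{rem}
Over $\C$, Yin proved that $\mh(X)$ is finite-dimensional if and only if, for every $n$, the subalgebra of $\CH^{*}(X^{n})\otimes\Q$ generated by divisors and diagonals injects into cohomology \cite{Yin}. This injectivity, also conjectured by Voisin, therefore holds under (a) or (b). Theorem \ref{thm:cycles} (2) is a case of Bloch's conjecture. For isometries which come from automorphisms or derived autoequivalences, see \cite{CL} and the references there.
\end{rem}

The proof of Theorem \ref{thm:main} has three steps. First, we average the Kuga--Satake correspondence over the space of quartic surfaces. This shows that all quartics in a dense open subset have finite-dimensional motives. Second, if $\rho(X)\geq4$, then $X$ carries a $\Q$-divisor of square $4$, although its integral polarizations may all have very large degree. Since rational orthogonal groups are dense in real ones, $X$ is then isogenous to a quartic in that open subset, and isogenous $K3$ surfaces have isomorphic motives by a theorem of Huybrechts. Third, in characteristic $p$ we choose the $\Q$-divisor to be ample, lift it to characteristic $0$, and specialize the correspondences. The statement on $\bigwedge^{2}\mt(X)$ comes from commutators in the Clifford algebra. It reduces questions on antisymmetric cycles on $X\times X$ to known facts on $\mh^{2}$ of an abelian variety, and Theorems \ref{thm:cycles} and \ref{thm:CM} follow from it.

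Section \ref{sec:motives} collects facts on Chow motives, and Section \ref{sec:KS} treats the Kuga--Satake correspondence and its reduction. Section \ref{sec:small} deals with surfaces of small degree. The three theorems are proved in Sections \ref{sec:proof1}, \ref{sec:proof2} and \ref{sec:CM}. Section \ref{sec:examples} contains an application to hyperk\"ahler varieties and examples outside the range of Theorem \ref{thm:main}.

\section{Chow motives of $K3$ surfaces}\label{sec:motives}

This section fixes our conventions and records the standard facts we need.

From now on, Chow groups have rational coefficients. We use contravariant Chow motives, so that
\[
\Hom(\mh(Y),\mh(Y'))=\CH^{\dim Y}(Y\times Y'),\qquad \Hom(\LL^{i},\mh(Y))=\CH^{i}(Y)
\]
for connected smooth projective varieties $Y,Y'$. Cohomology means $\ell$-adic cohomology for a prime $\ell$ invertible in the base field, or singular cohomology over $\C$. For an abelian variety $B$, let $\mh(B)=\bigoplus_{i}\mh^{i}(B)$ be the canonical decomposition of \cite{DM}.

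\begin{thm}[Kimura]\label{thm:Kimura}
Motives of abelian varieties are finite-dimensional. Direct sums, direct summands and tensor products of finite-dimensional motives are finite-dimensional. A homologically trivial endomorphism of a finite-dimensional motive is nilpotent.
\end{thm}

\begin{proof}
See \cite{Kimura}; the last assertion is \cite[Proposition 7.5]{Kimura}.
\end{proof}

In particular, an endomorphism of a finite-dimensional motive is invertible if it acts as the identity on cohomology.

\begin{prop}\label{prop:h2}
Let $B$ be an abelian variety over an algebraically closed field. Then $\Hom(\LL^{3},\mh^{2}(B))=0$, and $\Hom(\LL,\mh^{2}(B))$ injects into cohomology.
\end{prop}

\begin{proof}
The group $\Hom(\LL^{j},\mh^{i}(B))$ is the subspace of $\CH^{j}(B)$ on which $[n]^{*}$ acts as $n^{i}$ for all $n$. It vanishes for $i<j$ by \cite{Beauville}, \cite{DM}. For $(i,j)=(2,1)$ it consists of the symmetric divisor classes, and it maps isomorphically onto $\mathrm{NS}(B)\otimes\Q$.
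\end{proof}

Let $X$ be a $K3$ surface over an algebraically closed field $k$. The class $o_{X}:=c_{2}(X)/24\in\CH^{2}(X)$ has degree $1$. For a non-degenerate subspace $N\subset\Pic(X)\otimes\Q$ with an orthogonal basis $D_{1},\dotsc,D_{r}$, we put
\[
\pi_{N}:=\Delta_{X}-o_{X}\times X-X\times o_{X}-\sum_{i=1}^{r}\frac{D_{i}\times D_{i}}{(D_{i},D_{i})}.
\]
This is a projector with $\tp{\pi_{N}}=\pi_{N}$, and it does not depend on the basis. Let $\mt_{N}(X)$ be its image. The cohomology of $\mt_{N}(X)$ is $N^{\perp}\subset H^{2}(X)$, and we have
\[
\mh(X)=\one\oplus\LL^{\oplus r}\oplus\mt_{N}(X)\oplus\LL^{2}.
\]
For $N=\Pic(X)\otimes\Q$, we write $\pi_{X}$ and $\mt(X)$; see \cite{KMP}. The motive $\mt(X)$ is a direct summand of every $\mt_{N}(X)$. The projector $\pi_{X}$ acts as the identity on zero-cycles of degree $0$. If $X$ has a model over a number field, then $\pi_{X}$ is Galois invariant, so it descends to that field.

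We shall use two standard properties of Chow groups with rational coefficients. Extension of the base field is injective on them. Moreover, for smooth projective schemes over a discrete valuation ring, there are specialization maps $\spe$ from the generic fiber to the special fiber. They are compatible with Chern classes, cycle classes, products and composition of correspondences; see \cite[Section 20.3]{Fulton}.

\begin{dfn}
We say that $M=\mt_{N}(X)$ is \textit{of Kuga--Satake type} if there is an abelian variety $B$ over $k$ such that $M$ is a direct summand of $\mh(B)$ and $\bigwedge^{2}M$ is a direct summand of $\mh(B)\otimes\LL$.
\end{dfn}

\begin{lem}\label{lem:formal}
Let $M=\mt_{N}(X)$.
\begin{enumerate}
\item[(1)] If $M$ is of Kuga--Satake type, with abelian variety $B$, then $M$ is a direct summand of $\mh^{2}(B)$ and $\bigwedge^{2}M$ is a direct summand of $\mh^{2}(B)\otimes\LL$.
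\item[(2)] If $M$ is of Kuga--Satake type, so is $\mt(X)$.
\item[(3)] Let $k'\supset k$ be algebraically closed. Then $M$ is of Kuga--Satake type if and only if $M_{k'}$ is.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Take $i\colon M\to\mh(B)$ and $r\colon\mh(B)\to M$ with $r\circ i=1$. Let $\pi^{2}$ be the projector onto $\mh^{2}(B)$. The cohomology of $M$ lies in degree $2$, so $r\circ\pi^{2}\circ i$ acts as the identity on it. Since $M$ is finite-dimensional, $r\circ\pi^{2}\circ i$ is invertible. The same argument applies to $\bigwedge^{2}M$, whose cohomology lies in degree $4$.

(2) The motives $\mt(X)$ and $\bigwedge^{2}\mt(X)$ are direct summands of $M$ and $\bigwedge^{2}M$.

(3) Suppose that $M_{k'}$ is of Kuga--Satake type. The abelian variety, the two split injections, their left inverses and the identities between them spread out over a smooth $k$-variety. We restrict them to a $k$-point. The converse is clear.
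\end{proof}

\section{The Kuga--Satake correspondence}\label{sec:KS}

Here we show that a finite-dimensional transcendental motive over $\C$ is of Kuga--Satake type, and that its good reductions are as well.

Let $X$ be a complex $K3$ surface. We put $T:=T(X)$, and let $C^{+}$ be its even Clifford algebra. The \textit{Kuga--Satake variety} is an abelian variety $A$, well defined up to isogeny, with $H^{1}(A,\Q)=C^{+}$; see \cite[Chapter 4]{Huybrechts-book}. Right multiplications by elements of $C^{+}$ preserve the Hodge structure. We fix $v_{0}\in T$ which is not isotropic. Then
\[
\kappa\colon T(1)\to\End(H^{1}(A,\Q)),\qquad \kappa(v)(x):=vxv_{0}
\]
is an injective morphism of Hodge structures. We have
\begin{equation}\label{eq:clifford}
\kappa(v)\kappa(w)(x)=v_{0}^{2}\cdot vwx,
\end{equation}
where $v_{0}^{2}$ is a non-zero scalar. A polarization of $A$ identifies $\End(H^{1}(A,\Q))(-1)$ with $H^{1}(A,\Q)^{\otimes2}\subset H^{2}(A\times A,\Q)$.

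\begin{thm}[OpenAI \cite{OpenAI-KS}]\label{thm:KS}
For every complex $K3$ surface $X$, the embedding $T(X)\to H^{2}(A\times A,\Q)$ given by $\kappa$ is induced by an algebraic cycle with rational coefficients on $X\times A\times A$.
\end{thm}

We put $\mathscr{E}:=\mh^{1}(A)\otimes\mh^{1}(A)^{\vee}$. This is an algebra in the category of Chow motives, and its cohomology is $\End(H^{1}(A,\Q))$. The polarization gives $\mh^{1}(A)^{\vee}\otimes\LL\simeq\mh^{1}(A)$ by \cite{Kunnemann}, so $\mathscr{E}\otimes\LL$ is a direct summand of $\mh^{2}(A\times A)$. By Theorem \ref{thm:KS}, the map $\kappa$ is induced by a morphism of Chow motives
\[
\alpha\colon\mt(X)\to\mathscr{E}\otimes\LL.
\]

\begin{lem}\label{lem:split}
Let $M$ and $M'$ be direct summands of motives $\mh(Y)\otimes\LL^{n}$, where $Y$ is a product of complex surfaces and abelian varieties. Let $f\colon M\to M'$ be injective on cohomology. Then there is $g\colon M'\to M$ such that $g\circ f$ acts as the identity on cohomology. If $M$ is finite-dimensional, then $f$ is a split injection.
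\end{lem}

\begin{proof}
The standard conjecture of Lefschetz type holds for surfaces, abelian varieties and their products. Hence homological and numerical equivalence agree on such products over $\C$; see \cite{Kleiman}. By \cite{Jannsen}, their homological motives generate a semisimple abelian category. In this category the kernel of $f$ is a direct summand of $M$ with zero cohomology, so it is zero. Thus $f$ has a left inverse modulo homological equivalence, and we take a lift $g$ of it. If $M$ is finite-dimensional, then $g\circ f$ is invertible by Theorem \ref{thm:Kimura}.
\end{proof}

\begin{prop}\label{prop:KStype}
If $\mt(X)$ is finite-dimensional, then it is of Kuga--Satake type with $B=A\times A$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:split}, the morphism $\alpha$ is a split injection. Using the product of $\mathscr{E}$, we form the composite
\[
\alpha_{2}\colon{\textstyle\bigwedge^{2}}\mt(X)\to\mt(X)\otimes\mt(X)\xrightarrow{\alpha\otimes\alpha}\mathscr{E}\otimes\mathscr{E}\otimes\LL^{2}\to\mathscr{E}\otimes\LL^{2}.
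\]
Let $e_{1},\dotsc,e_{m}$ be an orthogonal basis of $T$. By \eqref{eq:clifford}, for $i<j$ the morphism $\alpha_{2}$ sends $e_{i}\otimes e_{j}-e_{j}\otimes e_{i}$ to left multiplication by $\pm2v_{0}^{2}\,e_{i}e_{j}$. The elements $e_{i}e_{j}$ with $i<j$ are linearly independent in $C^{+}$, so $\alpha_{2}$ is injective on cohomology. Since $\bigwedge^{2}\mt(X)$ is finite-dimensional, $\alpha_{2}$ is a split injection by Lemma \ref{lem:split}.
\end{proof}

The first half of the next proof is the argument of Deligne \cite{Deligne72}.

\begin{prop}\label{prop:reduction}
Let $R$ be a complete discrete valuation ring with perfect residue field $k_{0}$ and fraction field $L$, and assume that an isomorphism $\overline{L}\simeq\C$ is given. Let $\X$ be a smooth projective family of $K3$ surfaces over $R$. Let $X_{0}$ be its geometric special fiber, and let $N\subset\Pic(X_{0})\otimes\Q$ be the specialization of $\Pic(\X_{\overline{L}})\otimes\Q$. If $\mt(\X_{\overline{L}})$ is finite-dimensional, then $\mt_{N}(X_{0})$ is of Kuga--Satake type.
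\end{prop}

\begin{proof}
Let $A$ be the Kuga--Satake variety of $\X_{\overline{L}}$. We may replace $L$ by a finite extension. Hence we may assume that $A$, its polarization and endomorphisms, the divisor classes on $\X_{\overline{L}}$, the morphisms $\alpha,\alpha_{2}$ and left inverses of them are all defined over $L$. By the semistable reduction theorem, we may also assume that the inertia group $I$ acts unipotently on
\[
H^{1}(A_{\overline{L}},\Q_{\ell})=C^{+}\otimes\Q_{\ell},
\]
where $\ell$ is invertible in $k_{0}$.

The group $I$ acts trivially on $T\otimes\Q_{\ell}(1)$ because $\X$ is smooth and proper. The map $\kappa\otimes\Q_{\ell}$ is Galois equivariant because $\alpha$ is defined over $L$. Hence $I$ commutes with every $\kappa(v)$, and by \eqref{eq:clifford} it commutes with left multiplication by $C^{+}$. It also commutes with right multiplication, which comes from $\End(A)\otimes\Q$. Therefore $I$ acts through the center of $C^{+}\otimes\Q_{\ell}$. This center is an \'etale $\Q_{\ell}$-algebra, so its only unipotent element is $1$. By the criterion of N\'eron--Ogg--Shafarevich, $A$ has good reduction.

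We can now apply $\spe$ to $\alpha$, $\alpha_{2}$ and their left inverses. Since $\spe(\pi_{\X_{\overline{L}}})=\pi_{N}$, we find that $\mt_{N}(X_{0})$ is of Kuga--Satake type, with $B$ the reduction of $A\times A$.
\end{proof}

\section{$K3$ surfaces of small degree}\label{sec:small}

Throughout this section the base field is $\C$. Let $\mathscr{F}_{2d}$ be the moduli stack of primitively polarized $K3$ surfaces of degree $2d$. We consider families $\X\to S$ of such surfaces, where $S$ is either a smooth connected variety or a dense open substack of $\mathscr{F}_{2d}$. We call $\X\to S$ a \textit{Franchetta family} if both of the following conditions hold:
\begin{itemize}
\item The morphism $S\to\mathscr{F}_{2d}$ is dominant.
\item If a class in $\CH^{2}(\X\times_{S}\X)$ is homologically trivial on the fibers, then its restriction to $\X_{s}\times\X_{s}$ is zero for every $s\in S(\C)$.
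\end{itemize}

\begin{thm}[Fu, Laterveer, Vial]\label{thm:FLV}
A Franchetta family exists in each degree $2d\in\Sigma$.
\end{thm}

\begin{proof}
The universal family has this property by \cite[Theorems 1.4 and 1.5]{FLV}. Under condition (a) we need only degree $4$, so we recall the short proof in that case.

Let $S\subset H^{0}(\PP^{3},\mathscr{O}(4))$ be the space of equations of smooth quartics. Two distinct points impose independent conditions on quartics. Hence the complement of the relative diagonal in $\X\times_{S}\X$ is an open subset of a vector bundle over $(\PP^{3}\times\PP^{3})\setminus\Delta$. The relative diagonal is irreducible of codimension $2$. By the localization sequence, $\CH^{2}(\X\times_{S}\X)$ is spanned by the relative diagonal and $H_{1}^{2}$, $H_{1}H_{2}$, $H_{2}^{2}$, where $H_{1},H_{2}$ are the two hyperplane classes. These four classes are linearly independent in the cohomology of each fiber. Indeed, the last three are non-zero and lie in different K\"unneth components, and only the diagonal acts non-trivially on $H^{2,0}$.
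\end{proof}

\begin{prop}\label{prop:open}
Let $\X\to S$ be a Franchetta family. There is a dense open $U\subset S$ such that $\mh(\X_{s})$ is finite-dimensional for every $s\in U(\C)$.
\end{prop}

\begin{proof}
Let $H\in\CH^{1}(\X)$ restrict to the polarization on each fiber. Using $H$ and $c_{2}(T_{\X/S})$, we define a class $\pi\in\CH^{2}(\X\times_{S}\X)$ which restricts to the projector $\pi_{\Q H}$ on each fiber.

Let $\Omega$ be an algebraic closure of the function field of $S$. The geometric generic fiber $\X_{\Omega}$ has Picard number $1$, because $S\to\mathscr{F}_{2d}$ is dominant. Hence $\pi$ restricts to $\pi_{\X_{\Omega}}$ on it. The field $\Omega$ is abstractly isomorphic to $\C$. By Theorem \ref{thm:KS} and Lemma \ref{lem:split}, there are an abelian variety $B$ over $\Omega$ and morphisms
\[
\alpha\colon\mh(\X_{\Omega})\to\mh(B),\qquad\beta\colon\mh(B)\to\mh(\X_{\Omega})
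\]
such that $\beta\circ\alpha$ and $\pi$ have the same $\ell$-adic class.

These objects spread out. We obtain a dense open $U\subset S$, a connected variety $U'$ with a finite \'etale morphism $\varphi\colon U'\to U$, a projective abelian scheme $\mathscr{B}\to U'$, and relative correspondences $\alpha,\beta$ over $U'$. (If $S$ is a stack, we first pass to a level cover.) Fiberwise cohomology classes are locally constant, so $\beta\circ\alpha$ and $\pi$ have the same class on every fiber over $U'$.

Let $n$ be the degree of $\varphi$. Pushing forward along the base change of $\varphi$, we define
\[
z:=\pi-\frac{1}{n}\varphi_{*}(\beta\circ\alpha)\in\CH^{2}(\X_{U}\times_{U}\X_{U}).
\]
Any extension of $z$ to $\X\times_{S}\X$ is homologically trivial on the fibers over $U$, and hence on all fibers. By the definition of a Franchetta family, it restricts to zero. Thus, for $s\in U(\C)$, we have
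\[
\pi_{s}=\frac{1}{n}\sum_{s'}\beta_{s'}\circ\alpha_{s'}\quad\text{in }\CH^{2}(\X_{s}\times\X_{s}),
\]
where $s'$ runs over the $n$ points of the fiber of $\varphi$ over $s$. This equality shows that $\mt_{\Q H}(\X_{s})$ is a direct summand of $\bigoplus_{s'}\mh(\mathscr{B}_{s'})$. Therefore $\mh(\X_{s})$ is finite-dimensional.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

We now pass from the open set of Proposition \ref{prop:open} to all surfaces satisfying (a) or (b). Two complex $K3$ surfaces $X,X'$ are called \textit{isogenous} if there is a Hodge isometry $H^{2}(X,\Q)\simeq H^{2}(X',\Q)$.

\begin{thm}[Huybrechts]\label{thm:Huybrechts}
Isogenous complex $K3$ surfaces have isomorphic Chow motives.
\end{thm}

\begin{proof}
See \cite[Theorem 0.2]{Huybrechts-isog}.
\end{proof}

For a non-degenerate quadratic space $W$ over $\Q$, the group $\mathrm{O}(W)$ is dense in $\mathrm{O}(W\otimes\R)$. Indeed, every real isometry is a product of reflections, and each reflection vector can be approximated by rational vectors. We use this fact in both of the following lemmas.

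\begin{lem}\label{lem:ample}
Let $X$ satisfy \textup{(a)} or \textup{(b)}. Then there is an ample class $D\in\Pic(X)\otimes\Q$ with $(D,D)\in\Sigma$. Under \textup{(a)}, we can take $(D,D)=4$.
\end{lem}

\begin{proof}
We put $W:=\Pic(X)\otimes\Q$. Under (a), the space $W\oplus\langle-4\rangle$ is indefinite of dimension at least $5$. It is isotropic by Meyer's theorem, so $W$ represents $4$; see \cite[Chapter IV]{Serre}. In either case we thus have $D_{0}\in W$ with $(D_{0},D_{0})\in\Sigma$.

By Witt's theorem, the orbit of $D_{0}$ under $\mathrm{O}(W\otimes\R)$ consists of all real classes with the same square. It therefore meets the ample cone, which is open. By density, the orbit under $\mathrm{O}(W)$ meets the ample cone as well.
\end{proof}

\begin{lem}\label{lem:isogeny}
Let $\X\to U$ be a family of polarized complex $K3$ surfaces of degree $2d$ such that $U\to\mathscr{F}_{2d}$ is dominant. Let $X$ be a complex $K3$ surface with a class $D\in\Pic(X)\otimes\Q$ of square $2d$. Then $X$ is isogenous to $\X_{s}$ for some $s\in U(\C)$.
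\end{lem}

\begin{proof}
Let $\Lambda$ be the $K3$ lattice, let $h\in\Lambda$ be primitive of square $2d$, and put $W:=h^{\perp}\subset\Lambda\otimes\Q$. We consider the period domain
\[
\mathscr{D}:=\{\,[\omega]\in\PP(W\otimes\C)\mid(\omega,\omega)=0,\ (\omega,\overline{\omega})>0\,\}.
\]
The image of $U$ contains a dense open substack of $\mathscr{F}_{2d}$. By the local Torelli theorem, there is a non-empty open subset $V\subset\mathscr{D}$ each of whose points is the period of a marked fiber $\X_{s}$.

By Witt's theorem, there is an isometry $\psi\colon H^{2}(X,\Q)\to\Lambda\otimes\Q$ with $\psi(D)=h$. Since $D$ is algebraic, the line $\psi(H^{2,0}(X))$ is a point of $\mathscr{D}$. The group $\mathrm{O}(W\otimes\R)$ acts transitively on $\mathscr{D}$. Hence some $\gamma\in\mathrm{O}(W)$ moves this point into $V$, say to the period of $\X_{s}$. We extend $\gamma$ to $\Lambda\otimes\Q$ by $\gamma(h)=h$. Then $\gamma\circ\psi$, followed by the inverse of the marking, is a Hodge isometry from $H^{2}(X,\Q)$ to $H^{2}(\X_{s},\Q)$.
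\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
By Lemma \ref{lem:formal} (1), it suffices to show that $\mt(X)$ is of Kuga--Satake type. Let $D$ be an ample class as in Lemma \ref{lem:ample}.

Suppose first that $k=\C$. We take a Franchetta family of degree $(D,D)$ and an open set $U$ as in Proposition \ref{prop:open}. By Lemma \ref{lem:isogeny} and Theorem \ref{thm:Huybrechts}, we have $\mh(X)\simeq\mh(\X_{s})$ for some $s\in U(\C)$. Hence $\mt(X)$ is finite-dimensional, and Proposition \ref{prop:KStype} applies.

In general, $X$ is defined over a countable algebraically closed subfield of $k$, and its Picard group does not change under the extension to $k$. By Lemma \ref{lem:formal} (3), we may assume that $k$ is countable. If $k$ has characteristic $0$, we embed it in $\C$ and apply Lemma \ref{lem:formal} (3) once more.

Suppose that $k$ has characteristic $p>0$. Let $\mathscr{L}$ be an ample line bundle with class $mD$ for an integer $m>0$. By Deligne's lifting theorem \cite{Deligne81}, the pair $(X,\mathscr{L})$ lifts to a smooth projective family $\X$ with a line bundle, over a discrete valuation ring $R$ which is finite and flat over $W(k)$. Let $L$ be the fraction field of $R$. Since $k$ is countable, $\overline{L}$ has the cardinality of the continuum, so there is an isomorphism $\overline{L}\simeq\C$. The class of the lifted line bundle, divided by $m$, has square $(D,D)\in\Sigma$. Thus $\X_{\overline{L}}$ satisfies (b), and its motive is finite-dimensional by the case $k=\C$. By Proposition \ref{prop:reduction} and Lemma \ref{lem:formal} (2), the motive $\mt(X)$ is of Kuga--Satake type.
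\end{proof}

\section{Proof of Theorem \ref{thm:cycles}}\label{sec:proof2}

The following proposition is where the summand $\bigwedge^{2}M$ is used. We state it for $\mt_{N}(X)$, since this generality is needed in Section \ref{sec:CM}.

\begin{prop}\label{prop:rigid}
Let $M=\mt_{N}(X)$ be of Kuga--Satake type.
\begin{enumerate}
\item[(1)] If $f\in\End(M)$ is homologically trivial and $\tp{f}=-f$, then $f=0$.
\item[(2)] If $g\in\End(M)$ acts as the identity on cohomology and $\tp{g}\circ g=1$, then $g=1$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Since $\pi_{N}$ is symmetric, we have $(\pi_{N}\times\pi_{N})_{*}z=\pi_{N}\circ z\circ\pi_{N}$ for $z\in\CH^{2}(X\times X)$. Hence $\End(M)$ and $\Hom(\LL^{2},M\otimes M)$ are the same subspace of $\CH^{2}(X\times X)$, and transposition corresponds to the exchange of the two factors. Thus $f$ lies in $\Hom(\LL^{2},\bigwedge^{2}M)$. By Lemma \ref{lem:formal} (1), this space embeds in $\Hom(\LL,\mh^{2}(B))$, compatibly with cycle classes. Proposition \ref{prop:h2} gives $f=0$.

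(2) The transpose $\tp{g}$ also acts as the identity on cohomology. Applying (1) to $g-\tp{g}$, we get $g=\tp{g}$, and hence $(g-1)(g+1)=0$. The element $g-1$ is nilpotent by Theorem \ref{thm:Kimura}, so $g+1$ is invertible. Therefore $g=1$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:cycles}}]
(1) The classes of $a$ and $b$ lie in $\Hom(\LL^{2},\mt(X))$. Hence $a\times b-b\times a$ lies in $\Hom(\LL^{4},\bigwedge^{2}\mt(X))$. By Theorem \ref{thm:main}, this space embeds in $\Hom(\LL^{3},\mh^{2}(B))$, which is zero by Proposition \ref{prop:h2}. So $a\times b-b\times a$ is torsion in the integral Chow group. The Albanese variety of $X\times X$ is trivial, so this group has no torsion by the theorem of Rojtman and Milne \cite{Rojtman}, \cite{Milne}.

(2) This follows from Theorem \ref{thm:main} and Proposition \ref{prop:rigid} (2).

(3) Every rational Hodge class on $X\times X'$ is algebraic \cite{OpenAI-Hodge}. Hence $\phi$ is induced by some $f_{0}\colon\mt(X)\to\mt(X')$. The endomorphism $u:=c^{-1}\,\tp{f_{0}}\circ f_{0}$ is symmetric, and $u-1$ is nilpotent by Theorem \ref{thm:Kimura}. The binomial series defines $u^{-1/2}\in\Q[u]$, and $f:=f_{0}\circ u^{-1/2}$ induces $\phi$ and satisfies $\tp{f}\circ f=c$. The element $1-c^{-1}f\circ\tp{f}$ is a homologically trivial idempotent of $\mt(X')$, so it is zero. Thus $f$ is an isomorphism. If $f'$ is another isomorphism with the same properties, then (2) applied to $f^{-1}\circ f'$ gives $f'=f$.
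\end{proof}

\section{$K3$ surfaces with complex multiplication}\label{sec:CM}

We use the notation introduced before Theorem \ref{thm:CM}. Since $\rho(X_{\C})=22-[E:\Q]$, the surface $X_{\C}$ satisfies (a) or (b). Recall that the adjoint of $e\in E$ for the intersection product on $T(X_{\C})$ is $\overline{e}$; see \cite[Chapter 3, Section 3]{Huybrechts-book}. By Rizov's theorem, $\Gal(\overline{K}/K)$ acts on $T(X_{\C})\otimes\Q_{\ell}(1)$ through $(E\otimes\Q_{\ell})^{\times}$; see \cite[Theorem 2.1]{Ito}. In particular, it commutes with $E$.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:CM}}]
(1) By Proposition \ref{prop:KStype} and Lemma \ref{lem:formal} (1), we can take $B=A\times A$, where $A$ is the Kuga--Satake variety. The Mumford--Tate group of $A$ is a central extension of that of $T(X_{\C})(1)$, which is a torus. It is connected, reductive and solvable, so it is a torus. Thus $A$ has $CM$.

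(2) We choose $\theta\in E$ with $\overline{\theta}=-\theta$ and $E=\Q(\theta)$. This is possible because the purely imaginary elements form a $\Q$-vector space which lies in none of the finitely many proper subfields of $E$. The minimal polynomial $P$ of $\theta$ is even.

The Hodge conjecture holds for $X_{\C}\times X_{\C}$ by \cite{Buskin}, so $\theta$ is induced by some $f_{1}\in\End(\mt(X_{\C}))$. Then $f:=(f_{1}-\tp{f_{1}})/2$ induces $\theta$ and satisfies $\tp{f}=-f$. By Proposition \ref{prop:rigid} (1), it is the only endomorphism with these two properties.

The element $fP(f)$ is an odd polynomial in $f$, so it is antisymmetric. It is also homologically trivial. By Proposition \ref{prop:rigid} (1) again, we have $fP(f)=0$. On the other hand, $P(f)$ is nilpotent and $P(0)\neq0$, so $f$ is invertible. It follows that $P(f)=0$. Hence $\theta\mapsto f$ defines a homomorphism $\iota\colon E\to\End(\mt(X_{\C}))$ with $\tp{\iota(e)}=\iota(\overline{e})$. It is unique because $f$ is unique.

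It remains to descend $f$ to $K$. We spread $f$ out over a smooth connected $\overline{K}$-variety and restrict it to a $\overline{K}$-point. The result is an antisymmetric endomorphism of $\mt(X_{\overline{K}})$ which induces $\theta$. By uniqueness, it is equal to $f$, so $f$ is defined over $\overline{K}$. For $\sigma\in\Gal(\overline{K}/K)$, the conjugate $\sigma(f)$ is antisymmetric and acts on $\ell$-adic cohomology as $\sigma\theta\sigma^{-1}=\theta$. By uniqueness, we have $\sigma(f)=f$. Since our Chow groups have rational coefficients, $f$ is defined over $K$.

(3) Let $X_{v}$ be the special fiber of the model, and let $M\subset\mh(X_{v})$ be the image of $\spe(\pi_{X_{K}})$. We choose an isomorphism $\overline{K_{v}}\simeq\C$ which extends $K\subset\C$. By Proposition \ref{prop:reduction}, the motive $M$ is of Kuga--Satake type over an algebraic closure of the residue field.

The Frobenius endomorphism $\Fr$ of $\mh(X_{v})$ commutes with all endomorphisms of $\mh(X_{v})$, and $\tp{\Fr}\circ\Fr=q^{2}$; see \cite{Soule}. We put
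\[
g:=q^{-1}\Fr\circ\spe(\iota(\overline{\eta}_{v}))\in\End(M).
\]
By (2) and $\eta_{v}\overline{\eta}_{v}=1$, we have $\tp{g}\circ g=1$. By the definition of $\eta_{v}$, the endomorphism $g$ acts as the identity on $\ell$-adic cohomology. Proposition \ref{prop:rigid} (2) gives $g=1$ over the algebraic closure, and hence over the residue field. Therefore $\Fr=\spe(\iota(q\eta_{v}))$ on $M$.
\end{proof}

\section{Examples}\label{sec:examples}

We end with an application in higher dimension and a description of what remains open. The base field is $\C$.

\begin{exm}
Every projective hyperk\"ahler variety $Y$ of $K3^{[n]}$-type with $n\geq2$ and Picard number at least $5$ has a motive of abelian type. Indeed, the algebraic part of its Mukai lattice is indefinite of rank at least $6$, so it is isotropic. By \cite[Proposition 4.1]{Huybrechts-cubic}, the variety $Y$ is birational to a moduli space $Y'$ of twisted stable sheaves on a $K3$ surface $X$. Comparing transcendental ranks gives $\rho(X)=\rho(Y)-1\geq4$. We have $\mh(Y)\simeq\mh(Y')$ by \cite{Riess}, and $\mh(Y')$ is a direct summand of a sum of twists of motives $\mh(X^{m})$ by \cite[Theorem 0.1]{Bulles}. Now Theorem \ref{thm:main} applies.
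\end{exm}

\begin{exm}\label{ex:fail}
Every even lattice of signature $(1,\rho-1)$ with $\rho\leq10$ is the Picard lattice of a $K3$ surface; see \cite[Chapter 14, Corollary 3.1]{Huybrechts-book}. The following lattices violate (b).

For $\langle26\rangle$ and $\langle26\rangle\oplus\langle-52\rangle$, the square of every non-zero rational vector has odd $13$-adic valuation, because $2$ is not a square modulo $13$. On the other hand, all elements of $\Sigma$ are prime to $13$.

For rank $3$, we use the prime $p=479$. The numbers $2,3,5,7,11$ are squares modulo $p$, while $-1$ and $13$ are not. Hence all elements of $\Sigma$ are squares in $\Q_{p}$. We consider the form
\[
-2x^{2}+2p(y^{2}-13z^{2}).
\]
Its second term is zero or has odd $p$-adic valuation. Therefore a non-zero value with even valuation lies in the square class of $-2$, and it is not a square in $\Q_{p}$. So the bound $4$ in Lemma \ref{lem:ample} cannot be lowered.
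\end{exm}

\begin{rem}\label{rem:phantom}
For an arbitrary complex $K3$ surface $X$, there is a decomposition $\mt(X)=M\oplus M'$ with $M$ of abelian type and $H^{*}(M')=0$. To see this, we take $\alpha\colon\mt(X)\to\mh(B)$ and $\beta\colon\mh(B)\to\mt(X)$ from Theorem \ref{thm:KS} and Lemma \ref{lem:split}, and we put $u:=\beta\circ\alpha$ and $e:=\alpha\circ\beta$. By Theorem \ref{thm:Kimura}, we have $(e^{2}-e)^{n}=0$ for some $n$. Hence
\[
u^{n+1}(u-1)^{n}=\beta\circ(e^{2}-e)^{n}\circ\alpha=0.
\]
The generalized eigenspaces of $u$ for the eigenvalues $1$ and $0$ are the required $M$ and $M'$. Theorem \ref{thm:main} shows that $M'=0$ under (a) or (b). We do not know whether $M'=0$ for the surfaces of Example \ref{ex:fail}.
\end{rem}

\end{document}
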